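\documentclass[11pt]{amsart}
\usepackage{amsmath,amsfonts,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{dfn}{Definition}[section]
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{rmk}[dfn]{Remark}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem*{qst}{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cG}{{\mathcal G}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\DC}{\mathrm{DC}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title{Ergodic Katok examples for Newton's equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
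We show that the potential of a system of $n\geq2$ harmonic oscillators has arbitrarily $C^\infty$-small perturbations for which Newton's equation is ergodic, and even weakly mixing, on a prescribed sequence of energy levels tending to the minimum. Each of these levels carries exactly $n$ periodic orbits. Ergodic perturbations depending on positions and momenta were found by A.~Katok in 1973. Ours depend on the positions only.
\end{abstract}

\maketitle

\section{Introduction}
Let $n\geq2$ and let $\cP$ be the set of smooth functions $U:\R^n\to\R$ with everywhere positive definite Hessian and with $U(0)=0$, $dU(0)=0$. Newton's equation $\ddot q=-\nabla U(q)$ is the Hamiltonian system on $\R^{2n}$ given by
\begin{equation*}
H_U(q,p)\,:=\ \tfrac12|p|^2\,+\,U(q)\,.
\end{equation*}
For $E>0$ the level $H_U^{-1}(E)$ is a strictly convex sphere and the flow preserves its Liouville probability measure. The flow on the level is \textit{ergodic} if its only invariant $L^2$-functions are the constants. It is \textit{weakly mixing} if, in addition, it has no eigenfunction with non-zero frequency.

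The simplest potentials are the harmonic ones, $U_\omega(q):=\frac12\sum_j\omega_j^2q_j^2$ with $\omega\in(0,+\infty)^n$. A classical problem, which was behind the experiment of Fermi, Pasta and Ulam \cite{FPU55}, is whether a weak anharmonic force can make such a system ergodic. KAM theory shows that this fails whenever the perturbation creates enough twist, and generic Hamiltonians are not ergodic \cite{MM74}. On the other hand, Katok used the approximation by conjugation method of \cite{AK70} to prove the following.

\begin{thm}[\cite{Kat73}]\label{thm:katok}
An energy level of $H_{U_\omega}$ can be $C^\infty$-approximated by hypersurfaces of $\R^{2n}$ whose Hamiltonian flow is ergodic and has exactly $n$ periodic orbits.
\end{thm}

The same paper contains the Finsler metrics on $S^2$ with two closed geodesics, in an integrable and in an ergodic version. We refer to \cite{FK04,Sch14,AGZ18} for later developments. In the ergodic examples there is no control on how the Hamiltonian depends on the momenta, so they do not describe a particle moving in a force field. Benedetti \cite{Ben16} gave the \textit{integrable} examples such a meaning, by realising them as low energy levels of magnetic flows on $S^2$. His magnetic system changes with the energy, and he obtains a fixed system only by leaving the physical Hamiltonians, which form too small a class, for general fibrewise convex ones. This leads us to ask whether the full strength of Katok's theorem is available in classical mechanics.

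\begin{qst}
Can the hypersurfaces in Theorem \ref{thm:katok} be obtained by perturbing only the potential? Can a single potential have such levels at arbitrarily low energies?
\end{qst}

The ergodic mechanical systems known to us owe their ergodicity to hyperbolicity. This is the case for the potentials on the two-torus of Knauf \cite{Kna87} and of Donnay and Liverani \cite{DL91}, and for the ergodic Riemannian metrics discussed in \cite{BGR26}. Close to integrable systems one can create positive metric entropy, for area-preserving maps \cite{BT19} and for metrics near the round two-sphere \cite{PLE26}, but this says nothing about the dynamics on most of the phase space. To our knowledge no potential in $\cP$ with an ergodic level was known, even far from the harmonic ones.

In this paper we answer both parts of the question affirmatively, in every dimension.

\begin{thm}\label{thm:main}
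Let $n\geq2$, let $\omega\in(0,+\infty)^n$ and let $E_1>E_2>\dots$ be positive numbers tending to zero. For all $r\in\mathbb N$ and $\eps>0$ there exists a smooth compactly supported function $V:\R^n\to\R$ with $\|V\|_{C^r}<\eps$ such that $U:=U_\omega+V$ belongs to $\cP$ and, for every $k$, the flow of $\ddot q=-\nabla U(q)$ on $H_U^{-1}(E_k)$
\begin{itemize}
\item is weakly mixing, and in particular ergodic;
\item has exactly $n$ periodic orbits.
\end{itemize}
\end{thm}

\begin{rmk}
On these levels almost every orbit is dense. Along almost every orbit the time averages of $p_1^2,\dots,p_n^2$ coincide, since the Liouville measure is invariant under rotations of $p$. Thus, the equipartition of energy sought in \cite{FPU55} can be produced by arbitrarily weak forces. By \cite{Wei73}, $n$ is the least possible number of periodic orbits at low energy. We do not know if the sequence $(E_k)$ can be replaced by an interval.
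\end{rmk}

A hypersurface modulo symplectomorphisms depends, roughly speaking, on a function of $2n-2$ variables, whereas a potential is a function of $n$ variables. For $n\geq3$ one should therefore not expect to turn a given Katok example into a Newtonian one. Instead, we carry out the approximation by conjugation inside the class $\cP$. The place of the periodic flows in the usual scheme is taken by the \textit{linearisable} levels. These are strictly contactomorphic to an ellipsoid with Diophantine frequencies, through a map commuting with time reversal (Definition \ref{dfn:lin}). They are abundant because of the next proposition. Here and below, convergence of potentials is in the $C^\infty$-topology, with differences supported in a fixed compact set.

\begin{prp}\label{prp:stab}
Let $U\in\cP$ have a linearisable level $H_U^{-1}(E)$, let $\mathcal O\subset\R^n$ be a neighbourhood of $\{U=E\}$, and let $U_i\to U$ in $\cP$. For large $i$ there exist $U_i'\in\cP$, equal to $U_i$ outside $\mathcal O$ and converging to $U$, such that $H_{U_i'}^{-1}(E)$ is linearisable.
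\end{prp}

The reason is that a change of the potential near a point of $\{U=E\}$ is felt only by orbits which almost come to rest there, so that it is localised in phase space. By reversibility, every invariant torus contains points of rest, however distorted it is. Hence, a thin layer along $\{U=E\}$ controls the averages over all the tori. The same layer also controls the harmonics along one resonance, and this allows us to stretch the tori in one direction at a time.

The other ingredients are adapted from known methods: Newton's scheme with counterterms \cite{Mos67}, conjugations by quarter turns with polynomial estimates \cite{FS05}, and the Baire category form of the Anosov--Katok construction \cite{FH77}.

The paper is organised as follows. Section \ref{sec:layer} studies the boundary layer, using an inversion formula of Abel type which is checked in the Appendix. Section \ref{sec:kam} contains a quantitative version of Proposition \ref{prp:stab}. Theorem \ref{thm:main} is proved in Section \ref{sec:ex}.

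\section{The boundary layer}\label{sec:layer}
We first fix the notation. Let $S\subset\R^{2n}$ be the unit sphere and let $\cH\cong C^\infty(S)$ be the space of smooth functions on $\R^{2n}\setminus\{0\}$ which are positively homogeneous of degree two. We write $\cH^+$ and $\cH^-$ for the functions which are even and odd in $p$, and $\cN\subset\cH^+$ for those depending only on $q$ and $|p|$. A sequence in $\cN$ is \textit{negligible} if it tends to zero in $C^\infty(S)$ and its supports in $S$ shrink to $\{p=0\}$.

Let $\cG$ be the group of symplectomorphisms of $\R^{2n}\setminus\{0\}$ commuting with positive dilations and with $(q,p)\mapsto(q,-p)$. We denote by $X_u$ and $\phi_u^t$ the Hamiltonian vector field and flow of $u$. If $u\in\cH^-$, then $\phi^t_u\in\cG$.

We use the action-angle coordinates $q_j=\sqrt{2I_j}\cos\theta_j$, $p_j=-\sqrt{2I_j}\sin\theta_j$, in which Hamilton's equations read $\dot\theta=\partial_Iu$, $\dot I=-\partial_\theta u$. The average over $\theta\in\T^n$ is denoted by $\av{\cdot}$. We set $L_\alpha:=\alpha\cdot I\in\cH^+$ and $\partial_\alpha:=\alpha\cdot\partial_\theta$. For $\gamma>0$ and $\tau\in\mathbb N$, let $\DC(\gamma,\tau)$ be the set of $\alpha\in(0,+\infty)^n$ such that
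\begin{equation}\label{eq:dc}
|k\cdot\alpha|\ \geq\ \gamma|k|^{-\tau}
\end{equation}
for all $k\in\Z^n\setminus\{0\}$. Such vectors are called Diophantine.

For $U\in\cP$ and $E>0$ there is a unique $K_{U,E}\in\cN$ with $\{K_{U,E}=1\}=H_U^{-1}(E)$. On this hypersurface the flows of $K_{U,E}$ and of $H_U$ have the same orbits and equivalent Liouville measures.

\begin{dfn}\label{dfn:lin}
A \emph{linearised system} is a triple $(K,\Phi,\alpha)$ with $K\in\cN$, $\Phi\in\cG$, $\alpha$ Diophantine and $K\circ\Phi=L_\alpha$. The level $H_U^{-1}(E)$ is \emph{linearisable} if $K_{U,E}$ is part of such a triple.
\end{dfn}

If $\omega$ is Diophantine, every level of $H_{U_\omega}$ is linearisable by a linear map. The next lemma lets us work in the vector space $\cN$ rather than with potentials.

\begin{lem}\label{lem:pot}
Let $U_i\to U$ in $\cP$, let $(f_i)$ be negligible and let $\mathcal O$ be a neighbourhood of $\{U=E\}$. For large $i$ there exist $U_i'\in\cP$, equal to $U_i$ outside $\mathcal O$ and converging to $U$, such that $K_{U_i',E}=K_{U_i,E}+f_i$.
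\end{lem}
\begin{proof}
We may assume that $\mathcal O$ is bounded and stays away from the origin. The functions $\kappa_i:=(K_{U_i,E}-1)/(H_{U_i}-E)$ are smooth and positive near $H_U^{-1}(E)$, where they converge smoothly to a positive function. Let $\chi$ be a cut-off function of $H_U$, equal to $1$ near this level and with thin support. For large $i$,
\[
\big\{K_{U_i,E}+f_i=1\big\}\ =\ \big\{H_{U_i}+\chi f_i/\kappa_i=E\big\}\,.
\]
By Whitney's theorem on even functions \cite{Whi43} and Seeley's extension theorem \cite{See64}, we can write $\chi f_i/\kappa_i=\delta_i(q,|p|^2/2)$, where $\delta_i(q,s)$ is smooth on $\R^n\times\R$, tends to zero uniformly with all derivatives, and vanishes for $q\notin\mathcal O$. The equation $s+\delta_i(q,s)=E-U_i(q)$ has a unique solution $s=s_i(q)$, and we put $U_i':=E-s_i$.
\end{proof}

For a homogeneous function or map, $\|\cdot\|_r$ is the maximum on $S$ of the norms of the derivatives of order at most $r$. For $\lambda\geq1$ we also use the rescaled norms
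\[
|e|_{r,\lambda}\,:=\ \max_{0\leq i\leq r}\lambda^{-i}\|e\|_i\,.
\]
Our estimates involve a parameter $B\geq2$. We write $X\lesssim Y$ if $X\leq B^CY$, where $C$ depends only on $n$ and on the integer parameters at hand, such as orders of differentiation.

We will freely use the interpolation inequalities for the norms $\|\cdot\|_r$ and the following standard estimates (see \cite{Ham82}):
\begin{equation}\label{eq:tame}
\begin{aligned}
\|e\circ\Phi\|_i\ &\lesssim\ \|e\|_i+\|e\|_1\|\Phi\|_i&&\text{if }\ \|\Phi^{\pm1}\|_1\lesssim1\,,\\
\|\phi_u^t-\id\|_i\ &\leq\ C_i\|u\|_{i+1}&&\text{if }\ \|u\|_2\leq1,\ |t|\leq1\,.
\end{aligned}
\end{equation}
\smallskip

We now describe the perturbations that we are going to use. Let $\Phi=(Q,P)\in\cG$ and call $(x,y)$ the variables in its domain. The map $Q$ is even in $y$ and $P$ is odd in $y$. Hence, $Q_0:=Q(\cdot,0)$ is a homogeneous diffeomorphism of $\R^n\setminus\{0\}$ and $D(x):=\partial_yP(x,0)$ is invertible. Write $Q_0^{-1}(q)=R(q)\xi(q)$ with $R>0$ and $|\xi|=1$. If $F\in C_c^\infty(S^{n-1}\times\R^n)$ is radial in the second variable, then
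\[
F^\sharp(q,p)\,:=\ R(q)^2\,F\big(\xi(q),\,p/R(q)\big)\,,
\]
extended by zero to $q=0$, belongs to $\cN$. We have
\begin{equation}\label{eq:sharp}
F^\sharp\circ\Phi\ =\ R(Q)^2F(X,Y)\,,\qquad X:=\xi(Q)\,,\quad Y:=P/R(Q)\,.
\end{equation}
For $(x,y)\in S$ define $\hat x\in S^{n-1}$ by $\hat x_j:=\pm\sqrt{x_j^2+y_j^2}$, with the sign of $x_j$. Notice that $|x-\hat x|\leq|y|$. Suppose that $\|\Phi\|_2$ and $\|\Phi^{-1}\|_1$ are at most $B$. Then $|D^{\pm1}|\lesssim1$. Moreover, $|y|\lesssim|Y|$ on $S$, because $\Phi^{-1}$ is Lipschitz and preserves $\{p=0\}$. For $|y|\leq B^{-C}$, Taylor's formula gives on $S$
\begin{equation}\label{eq:taylor}
|R(Q)-1|\,+\,|X-x|\,+\,|Y-D(\hat x)y|\ \lesssim\ |y|^2\,.
\end{equation}

The first result says that functions in $\cN$ can be given prescribed averages over all the tori of $\Phi$, including the degenerate ones.

\begin{lem}\label{lem:av}
For all $r,l\in\mathbb N$ there exists $s\in\mathbb N$ with the following property. Let $B\geq2$, $\lambda\geq1$ and $\Phi\in\cG$ satisfy
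\begin{equation}\label{eq:bdd}
\|\Phi\|_2\leq B\,,\qquad\|\Phi^{-1}\|_1\leq B\,,\qquad\|\Phi\|_i\leq B\lambda^{i-1}\quad(1\leq i\leq s)\,.
\end{equation}
For every $\T^n$-invariant $a\in\cH$ there exists $f\in\cN$, supported in $\{|p|\leq|q|/B\}$, such that
\[
|f|_{r,\lambda}\ \lesssim\ \lambda^n|a|_{s,\lambda}\,,\qquad\|\av{f\circ\Phi}-a\|_0\ \lesssim\ \lambda^{-l}|a|_{s,\lambda}\,.
\]
\end{lem}
\begin{proof}
We may assume that $\lambda$ exceeds a large power of $B$, as otherwise $f=0$ works. The integer $s$ will be increased finitely many times.

We start from a model problem. Let $A$ be a positive definite symmetric matrix with $|A^{\pm1}|\lesssim1$ and let $b$ be a smooth compactly supported $\T^n$-invariant function on $\R^{2n}$. In the Appendix we construct a smooth function $T_Ab$ on $\R^n$, linear in $b$ and even in each variable, such that
\begin{gather}
\big\langle e^{-Ay\cdot y/2}\,T_Ab(x)\big\rangle\ =\ b\,,\label{eq:abel}\\
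\big|\partial_x^i\partial_A^j\,T_Ab(x)\big|\ \lesssim\ w(x)\,\|b\|_{C^{2(i+n)}}\,,\qquad w(x):=\prod_{k=1}^n(1+|x_k|)\,.\label{eq:abelest}
\end{gather}
Multiply $a$ by a radial cut-off function, equal to $1$ on $S$ and supported in $\{1/2\leq|z|\leq2\}$, and call the result $\tilde a$. Put $b(z):=\tilde a(z/\lambda)$, so that $\|b\|_{C^i}\lesssim|a|_{i,\lambda}$. Let $A(\xi):=D(\xi)^TD(\xi)$ and let $\chi$ be a radial cut-off function on $\R^n$, equal to $1$ near $0$ and supported in the unit ball. We define
\[
\mathcal Ra\,:=\ F^\sharp\,,\qquad F(\xi,p)\,:=\ \chi(B^2p)\,e^{-\lambda^2|p|^2/2}\,\big(T_{A(\xi)}b\big)(\lambda\xi)\,.
\]
Since $R(q)\leq B|q|$, the support of $\mathcal Ra$ is as required. By \eqref{eq:bdd} and the chain rule, on this support the $i$-th derivatives of $R$, $\lambda\xi$, $\lambda p/R$ and $A(\xi)$ are $\lesssim\lambda^i$ for $1\leq i<s$. Therefore, for any given $i$ and for $s$ large,
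\begin{equation}\label{eq:high}
|\mathcal Ra|_{i,\lambda}\,+\,|\mathcal Ra\circ\Phi|_{i,\lambda}\ \lesssim\ \lambda^n|a|_{s,\lambda}\,.
\end{equation}

We claim that $\mathcal Ea:=a-\av{\mathcal Ra\circ\Phi}$ satisfies
\begin{equation}\label{eq:low}
\|\mathcal Ea\|_0\ \lesssim\ \lambda^{-1}|a|_{s,\lambda}\,.
\end{equation}
By continuity it is enough to consider a torus in $S$ on which all actions are positive. We compare $\mathcal Ra\circ\Phi$ with
\[
\mathcal M(x,y)\,:=\ e^{-\lambda^2A(\hat x)y\cdot y/2}\,\big(T_{A(\hat x)}b\big)(\lambda x)\,.
\]
The signs of the $x_j$ cut the torus into $2^n$ sectors, and $\hat x$ is constant on each of them. For a fixed matrix $A$ all sectors contribute equally to \eqref{eq:abel}, since $T_Ab$ is even in each variable. Thus, each sector contributes $2^{-n}a$ to $\av{\mathcal M}$, and $\av{\mathcal M}=a$.

Where $|y|\geq\lambda^{-1/2}$, both $|\mathcal M|$ and $|\mathcal Ra\circ\Phi|$ are $\lesssim\lambda^ne^{-\lambda/B^C}|a|_{s,\lambda}\lesssim\lambda^{-1}|a|_{s,\lambda}$. Where $|y|\leq\lambda^{-1/2}$, we have $\lambda|X-x|\lesssim1$, and \eqref{eq:taylor} and \eqref{eq:abelest} yield
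\begin{align*}
|\mathcal Ra\circ\Phi-\mathcal M|\ &\lesssim\ \big(|y|+\lambda|y|^2+\lambda^2|y|^3\big)\,e^{-2\lambda^2|y|^2/B^C}w(\lambda x)\,|a|_{s,\lambda}\\
&\lesssim\ \lambda^{-1}e^{-\lambda^2|y|^2/B^C}w(\lambda x)\,|a|_{s,\lambda}\,.
\end{align*}
The average of $e^{-\lambda^2|y|^2/B^C}w(\lambda x)$ is a product of $n$ factors of the form
\[
\frac1{2\pi}\int_0^{2\pi}\big(1+t|\cos\theta|\big)\,e^{-t^2\sin^2\theta/B^C}d\theta\ \leq\ 1+B^{C/2}\,,\qquad t\geq0\,.
\]
This proves \eqref{eq:low}.

Interpolating between \eqref{eq:low} and \eqref{eq:high}, the latter used at order $2(n+1)i$, we get $|\mathcal Ea|_{i,\lambda}\lesssim\lambda^{-1/2}|a|_{s,\lambda}$ for any given $i$ and $s$ large. We can apply this $2l$ times. The function $f:=\mathcal R(1+\mathcal E+\dots+\mathcal E^{2l-1})a$ satisfies $a-\av{f\circ\Phi}=\mathcal E^{2l}a$, and the lemma follows.
\end{proof}

Next we prescribe the harmonics along a resonance, this time away from the degenerate tori. An \textit{inner cone} is a closed cone contained in $(0,+\infty)^n\cup\{0\}$. Let $\mathcal W^+$ and $\mathcal W^-$ be the spaces of smooth functions $G(I,\psi)$ on $(0,+\infty)^n\times\T$ which are homogeneous of degree one in $I$, vanish for $I$ outside an inner cone, and are respectively even and odd in $\psi$. A \textit{profile} is a smooth function $Z(\xi,p)$ on $S^{n-1}\times\R^n$ which is radial in $p$ and has compact support contained in $\{\xi_1,\dots,\xi_n>0\}$. A family of functions of either kind is \textit{bounded} if it is $C^\infty$-bounded and the inner cone, or the compact set, can be chosen uniformly. For a profile $Z$ and $N\geq1$ we set
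\[
f_{Z,N}\,:=\ F^\sharp\,,\qquad F(\xi,p)\,:=\ N^nZ(\xi,Np)\,.
\]

Suppose that $Z$ is bounded and that $\Phi^{\pm1}$ are $C^\infty$-bounded as $N\to\infty$. Then $\|f_{Z,N}\|_i=O(N^{n+i})$, and $|p|=O(|q|/N)$ on the support of $f_{Z,N}$. By \eqref{eq:sharp} and \eqref{eq:taylor}, on the support of $f_{Z,N}\circ\Phi$ in $S$ the actions are bounded away from zero and $\theta=O(1/N)$. At $\theta=0$ we have $R(Q)=1$, $X=\hat x=(\sqrt{2I_j})_j$ and $Y=0$, and the matrix $\Omega(I):=\partial_\theta Y=-D(\hat x)\operatorname{diag}(\hat x)$ is invertible. Hence, on $S$,
\begin{equation}\label{eq:zoom}
f_{Z,N}\circ\Phi\,(I,\eta/N)\ =\ N^n\Big(Z\big(\hat x,\Omega\eta\big)+N^{-1}Z'(I,\eta)\Big)\,,
\end{equation}
where $Z'$ is $C^\infty$-bounded and supported in a fixed compact subset of $\{I_j>0\}\times\R^n$. If $\widehat{\ \ }$ denotes the Fourier transform in the second variable, the $k$-th Fourier coefficient of $f_{Z,N}\circ\Phi$ in the angles is therefore
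\begin{equation}\label{eq:coef}
(2\pi)^{-n}\Big(|\det\Omega|^{-1}\,\widehat Z\big(\hat x,\Omega^{-T}k/N\big)\,+\,N^{-1}\widehat{Z'}(I,k/N)\Big)\,.
\end{equation}

For $m\in\Z^n\setminus\{0\}$, let $\av{\cdot}_m$ be the average over the subgroup $\{m\cdot\theta=0\}$ of $\T^n$. It retains the Fourier modes in $\Z m$.

\begin{lem}\label{lem:res}
Fix $l\in\mathbb N$. Let $\Phi^{\pm1}$ range in a $C^\infty$-bounded subset of $\cG$ and let $G$ range in a bounded subset of $\mathcal W^+$. For $m\in\Z^n$ with $N:=|m|$ large, there exists a profile $Z$, ranging in a bounded set, such that for every $i$
\[
\big\|\av{f_{Z,N}\circ\Phi}_m-G(I,m\cdot\theta)\big\|_i\ =\ O(N^{i-l})\,.
\]
\end{lem}
\begin{proof}
Choose an even $\chi\in C_c^\infty(\R)$ with $\sum_{j\in\Z}\chi(\psi+2\pi j)=1$ and put
\[
\Gamma(I,t)\,:=\ \frac1{2\pi}\int_\R\chi(\psi)\,G(I,\psi)\cos(t\psi)\,d\psi\,.
\]
For $j\in\Z$, the number $\Gamma(I,j)$ is the $j$-th Fourier coefficient of $G(I,\cdot)$. Define $Z$ by
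\[
\widehat Z(\hat x,\zeta)\,:=\ (2\pi)^n|\det\Omega|\ \Gamma\Big(I,\frac{|\zeta|}{|\Omega^{-T}m/N|}\Big)\,.
\]
In the variable $t$, the function $\Gamma$ is even, entire of exponential type, and of Schwartz class on the real line. By the Paley--Wiener theorem, $Z$ is a profile and ranges in a bounded set. From \eqref{eq:coef} we obtain
\[
\av{f_{Z,N}\circ\Phi}_m\ =\ \big(G+N^{-1}G'\big)(I,m\cdot\theta)\,,
\]
where the Fourier coefficients of $G'$ are $(2\pi)^{-n}\widehat{Z'}(I,jm/N)$. They decay rapidly in $j$, uniformly in $m$ and together with their derivatives in $I$. Moreover, $G'$ is even because $f_{Z,N}\circ\Phi\in\cH^+$. So $G'$ ranges in a bounded subset of $\mathcal W^+$. We repeat the construction with $-G'$, add $N^{-1}$ times the new profile to $Z$, and stop after $l$ rounds.
\end{proof}

\section{The linearisable levels}\label{sec:kam}
In this section we prove Proposition \ref{prp:stab}. Let $\alpha\in\DC(\gamma,\tau)$, put $\nu:=\tau+n+1$, and let $g\in\cH^+$ satisfy $\av g=0$. Expanding in Fourier series along the $\T^n$-action, we find $u\in\cH^-$ with
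\begin{equation}\label{eq:coh}
\partial_\alpha u\ =\ g\,,\qquad\av u\ =\ 0\,,\qquad\|u\|_i\ \leq\ C_i\,\gamma^{-1}\|g\|_{i+\nu}\,.
\end{equation}
Here \eqref{eq:dc} is needed only for the modes which occur in $g$. Since the derivative of $L_\alpha$ along $X_u$ is $-\partial_\alpha u$, for every $e\in\cH^+$ we have
\begin{equation}\label{eq:step}
(L_\alpha+e)\circ\phi_u^1\ =\ L_\alpha\,+\,e\circ\phi_u^1\,-\,\int_0^1g\circ\phi_u^t\,dt\,.
\end{equation}

It will be essential that the smallness threshold in the next statement is \textit{linear} in $\gamma$ and \textit{polynomial} in the size of $\Phi$.

\begin{prp}\label{prp:kam}
For all $\tau,r\in\mathbb N$ there exists an integer $c\geq r+2$ with the following property. Let $B\geq2$, $0<\delta\leq B^{-c}$, $\alpha\in\DC(\gamma,\tau)$, $\Phi\in\cG$ and $e\in\cH^+$, and suppose that
\[
\|\Phi\|_c\leq B\,,\qquad\|\Phi^{-1}\|_1\leq B\,,\qquad\|e\|_c\leq\gamma\delta\,.
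\]
Then there exist $f\in\cN$, supported in $\{|p|\leq|q|/B\}$, and $\Psi\in\cG$ such that
\[
(L_\alpha+e+f\circ\Phi)\circ\Psi\ =\ L_\alpha\,,\qquad\gamma^{-1}\|f\|_r+\|\Psi-\id\|_r\ \leq\ \delta^{2/3}\,.
\]
\end{prp}
\begin{proof}
No upper bound on $\alpha$ is assumed. Dividing $\alpha$, $e$ and $f$ by $\gamma$, we can thus suppose that $\gamma=1$. We also take $r\geq10$ and set
\[
l_0:=8(r+\nu+n)\,,\qquad\lambda_0:=\delta^{-1/l_0}\,,\qquad\lambda_{j+1}:=\lambda_j^{3/2}\,,\qquad\Lambda_j:=\lambda_j^{6/5}=\lambda_{j+1}^{4/5}\,.
\]
Let $\mathcal S_\Lambda$ be the usual smoothing operators on $C^\infty(S)$. They satisfy $\|\mathcal S_\Lambda g\|_i\leq C_i\Lambda^{i-k}\|g\|_k$ for $i\geq k$ and $\|g-\mathcal S_\Lambda g\|_0\leq C_k\Lambda^{-k}\|g\|_k$. After averaging over $O(2n)$, they preserve $\cH^+$ and $\cN$.

We construct inductively $f_j\in\cN$ and $u_j\in\cH^-$. We put $\Psi_0:=\id$, $\Psi_{j+1}:=\Psi_j\circ\phi^1_{u_j}$ and $\Phi_j:=\Phi\circ\Psi_j$, and we define $e_j$ and $M_i(j)$ by
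\[
\Big(L_\alpha+e+\sum_{k<j}f_k\circ\Phi\Big)\circ\Psi_j\ =\ L_\alpha+e_j\,,\qquad M_i(j)\,:=\ 1+\|e_j\|_i+\|\Phi_j\|_i\,.
\]

\textit{One step.} We claim that for each integer $l\geq l_0$ there is $s(l)$ with the following property. If
\begin{equation}\label{eq:hyp}
\left\{\begin{aligned}
&\lambda_j\geq B^{s(l)}\,,\qquad\|\Psi_j-\id\|_r\leq\delta^{2/3}\,,\qquad\|e_j\|_0\leq\lambda_j^{-l}\,,\\
&M_i(j)\leq\lambda_j^{4i/5+1}\quad\text{for all }i\leq s(l)\,,
\end{aligned}\right.
\end{equation}
then $f_j$ and $u_j$ can be chosen so that, for all $i\geq0$,
\begin{align}
\|e_{j+1}\|_0\ &\leq\ \lambda_{j+1}^{-l-1}\,,\label{eq:a}\\
\|f_j\|_i+\|u_j\|_{i+1}\ &\leq\ B^{C_i}\Lambda_j^{i+\nu+1}\lambda_j^{n+1-l}\,,\label{eq:b}\\
M_i(j+1)\ &\leq\ B^{C_i}\big(M_i(j)+\Lambda_j^i\big)\,,\label{eq:c}
\end{align}
where $C_i$ is independent of $j$ and $l$.

We drop the index $j$ from $\lambda$ and $\Lambda$ and put $t:=5(l+n)$. Let $s\geq t$ be given by Lemma \ref{lem:av} for the pair $(t,l)$, and take $s(l)\geq s$. Since $4i/5+1\leq i-1$ for $i\geq10$, the map $\Phi_j$ satisfies \eqref{eq:bdd} with $B$ replaced by a fixed power $B^C\geq2B$. We have $\|e_j\|_s\leq\lambda^{s-l}$, so that $|e_j|_{s,\lambda}\lesssim\lambda^{-l}$ by interpolation. Lemma \ref{lem:av} with $a=-\av{e_j}$ gives $\tilde f\in\cN$, supported in $\{|p|\leq|q|/2B\}$, such that
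\[
|\tilde f|_{t,\lambda}\ \lesssim\ \lambda^{n-l}\,,\qquad\|\av{e_j+\tilde f\circ\Phi_j}\|_0\ \lesssim\ \lambda^{-2l}\,.
\]
Let $\chi$ be a cut-off function of $B|p|/|q|$, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,+\infty]$. Define
\[
f_j:=\chi\,\mathcal S_\Lambda\tilde f\,,\qquad\tilde e:=e_j+f_j\circ\Phi_j\,,\qquad g:=\mathcal S_\Lambda\tilde e-\av{\mathcal S_\Lambda\tilde e}\,,
\]
and let $u_j$ be given by \eqref{eq:coh}. We have $|\tilde e|_{t,\lambda}\lesssim\lambda^{n-l}$. As $(\lambda/\Lambda)^t=\lambda^{-l-n}$, both $\|f_j-\tilde f\|_0$ and $\|\tilde e-\mathcal S_\Lambda\tilde e\|_0$ are $\lesssim\lambda^{-2l}$. Hence, $\|\tilde e-g\|_0\lesssim\lambda^{-2l}$.

For $s(l)$ large, the constants implicit so far are smaller than $\lambda$. In particular, $\|\tilde f\|_0$ and $\|\tilde e\|_0$ are at most $\lambda^{n+1-l}$. The smoothing estimates and \eqref{eq:coh} now give \eqref{eq:b}, and the same bound for $\|g\|_i$. The norms $\|u_j\|_2$, $\|f_j\|_1$, $\|g\|_1$ and $\|\tilde e\|_1$ are at most $1$. By \eqref{eq:step},
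\[
e_{j+1}\ =\ \tilde e\circ\phi^1_{u_j}\,-\,\int_0^1g\circ\phi^{t'}_{u_j}\,dt'\,,
\]
and \eqref{eq:c} follows from \eqref{eq:tame} and \eqref{eq:b}. Finally,
\[
\|e_{j+1}\|_0\ \lesssim\ \|\tilde e-g\|_0+\|g\|_1\|u_j\|_1\ \lesssim\ \Lambda^{\nu+2}\lambda^{2n-2l}\,.
\]
Since $l\geq l_0$, this implies \eqref{eq:a} for $s(l)$ large. The claim is proved.
\smallskip

\textit{The iteration.} As long as the construction goes on, \eqref{eq:c} yields
\[
M_i(j)\ \leq\ \big(2B^{C_i}\big)^jM_i(0)\,\lambda_j^{4i/5}\,.
\]
We say that $l$ is available at time $j$ if $\lambda_k\geq B^{s(l)}$ and $\lambda_k\geq(2B^{C_i})^kM_i(0)$ for all $k\geq j$ and $i\leq s(l)$. This notion depends only on the initial data. Every $l$ is eventually available, because $\lambda_k=\lambda_0^{(3/2)^k}$. If $c$ is large, then $l_0$ is available at time $0$, because $\lambda_0\geq B^{c/l_0}$ and $M_i(0)\leq2B$ for $i\leq c$. We can thus choose integers $l_j\to\infty$ with $l_j\leq l_{j+1}\leq l_j+1$ such that $l_j$ is available at time $j$.

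We perform the $j$-th step with $l=l_j$. By \eqref{eq:b} and the choice of $l_0$, for large $c$ we have
\[
\|f_j\|_r+\|u_j\|_{r+1}\ \leq\ \lambda_j^{-3l_0/4}\,.
\]
These numbers add up to at most $2\delta^{3/4}$. Hence, $\sum_{k<j}\|f_k\|_r+\|\Psi_j-\id\|_r\leq\delta^{2/3}$ at all times. Together with \eqref{eq:a}, this shows that \eqref{eq:hyp} holds at every step. Since $l_j\to\infty$, the right-hand side of \eqref{eq:b} is summable in $j$ for every $i$. Therefore, $\sum f_j$ and $\Psi_j$ converge in $C^\infty$ to some $f\in\cN$ and $\Psi\in\cG$, while $e_j\to0$.
\end{proof}

\begin{cor}\label{cor:kam}
Let $(K,\Phi,\alpha)$ be a linearised system. Suppose that $K_i\to K$ in $\cN$ and that $\alpha_i\to\alpha$ within a fixed set $\DC(\gamma,\tau)$. For large $i$ there exist linearised systems $(K_i+f_i,\Phi_i,\alpha_i)$ such that $(f_i)$ is negligible and $\Phi_i\to\Phi$ in $C^\infty$.
\end{cor}
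\begin{proof}
The functions $e_i:=K_i\circ\Phi-L_{\alpha_i}$ tend to zero in $C^\infty$. Apply Proposition \ref{prp:kam} to them, letting $r$ and $B$ tend to infinity slowly enough.
\end{proof}

Proposition \ref{prp:stab} follows from Corollary \ref{cor:kam}, with $K_i=K_{U_i,E}$ and $\alpha_i=\alpha$, and from Lemma \ref{lem:pot}.

\section{The construction of the examples}\label{sec:ex}
We now show that a linearised system can be approximated by other linearised systems whose tori are almost equidistributed, and by others whose tori are traversed at different speeds. Theorem \ref{thm:main} will then follow from Baire's theorem. An \textit{approximation} of a linearised system $(K,\Phi,\alpha)$ is a sequence of linearised systems $(K_i,\Phi_i,\alpha_i)$ such that $(K_i-K)$ is negligible and $\alpha_i\to\alpha$. The maps $\Phi_i$ are not required to converge.
\bigskip

The first task is to bring the frequency vector close to a single resonance.

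\begin{lem}\label{lem:arith}
Let $\alpha$ be Diophantine, let $v$ be a unit vector orthogonal to $\alpha$ and let $l\geq3$. There exists a sequence of pairs $(m,\alpha')\in\Z^n\times\R^n$ with $N:=|m|\to\infty$, $m/N\to v$ and $\alpha'\to\alpha$ such that, for $\eps:=N^{-l}$,
\begin{enumerate}
\item $m\cdot\alpha'=N\eps$;
\item $|k\cdot\alpha'|\geq N^{-3}|k|^{-n-1}$ for all $k\in\Z^n\setminus\Z m$;
\item $\alpha'\in\DC(\eps,n+1)$;
\item $\alpha'\in\DC(\gamma_1,\tau_1)$, where $\gamma_1$ and $\tau_1$ do not depend on $N$.
\end{enumerate}
\end{lem}
\begin{proof}
For $t\to+\infty$, take an integer vector closest to $tv$ and let $m$ be the primitive integer vector with the same direction. Then $m/N\to v$ and $m\cdot\alpha$ is bounded. Moreover, $N\to\infty$, since no non-zero integer vector is orthogonal to $\alpha$.

The hyperplane defined by (1) has distance $O(1/N)$ from $\alpha$. Consider the ball of radius $1/N$ in it, centred at the point closest to $\alpha$. If $k\notin\Z m$, then $|k\wedge m|\geq1$, so the component of $k$ orthogonal to $m$ has length at least $1/N$. Hence, the inequality in (2) fails on a fraction $O(N^{-1}|k|^{-n-1})$ of the ball. Summing over $k$, we find for large $N$ a vector $\alpha'=\alpha+O(1/N)$ satisfying (1) and (2). These imply (3).

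Let $\alpha\in\DC(\gamma,\tau)$. If $|k|^{2(\tau+1)}\leq N$ and $N$ is large, then $|k\cdot\alpha'|\geq\frac\gamma2|k|^{-\tau}$. For the other $k$, (3) gives $|k\cdot\alpha'|\geq|k|^{-n-1-2l(\tau+1)}$. This proves (4).
\end{proof}

Given $W\in\mathcal W^-$ and a unit vector $v$, consider the flow on $(0,+\infty)^n\times\T$ defined by
\begin{equation}\label{eq:red}
\dot I\ =\ -v\,\partial_\psi W\,,\qquad\dot\psi\ =\ v\cdot\partial_IW\,.
\end{equation}
It is the identity for $I$ outside an inner cone, and we extend it in this way to the closed orthant. Let $I^t_v(I,\psi)$ be its first component. If $b$ is a continuous function on $[0,+\infty)^n\setminus\{0\}$, homogeneous of degree zero, we define another such function by
\[
P_{v,W}\,b\,(I)\,:=\ \frac1{2\pi}\int_\T b\big(I^1_v(I,\psi)\big)\,d\psi\,.
\]
From now on, functions $\varphi\in C^0(S)$ are extended to be homogeneous of degree zero.

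\begin{lem}\label{lem:abc}
Let $(K,\Phi,\alpha)$ be a linearised system, $v$ a unit vector orthogonal to $\alpha$, $W\in\mathcal W^-$ and $\varphi\in C^0(S)$. There exists an approximation $(K_i,\Phi_i,\alpha_i)$ such that $\av{\varphi\circ\Phi_i}$ converges uniformly to $P_{v,W}\av{\varphi\circ\Phi}$.
\end{lem}
\begin{proof}
By a diagonal argument it suffices to achieve $K_i\to K$ in $C^r$ for a given $r$, together with all the other requirements. Let $c$ be given by Proposition \ref{prp:kam} for this $r$ and for $\tau=n+1$. We fix a large integer $l$ and take $m$, $N$, $\alpha'$ and $\eps=N^{-l}$ from Lemma \ref{lem:arith}. Below, exponents called $C$ depend on $n$ and $c$, but \textit{not on} $l$. The constants in $O(\cdot)$ are only required to be independent of $N$.

By Lemma \ref{lem:arith}(4) and Corollary \ref{cor:kam}, there are linearised systems $(K',\Phi',\alpha')$ such that, as $N\to\infty$, the sequence $K'-K$ is negligible and $\Phi'\to\Phi$ in $C^\infty$.

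Let $h\in\cG$ be the time-one map of $N^{-1}W(I,m\cdot\theta)\in\cH^-$. Along the flow of this function, $(I,m\cdot\theta)$ solves \eqref{eq:red} with $m/N$ in place of $v$, and $\dot\theta=N^{-1}\partial_IW$. Hence, $\|h^{\pm1}\|_i=O(N^i)$ and
\begin{equation}\label{eq:h}
h(I,\theta)\ =\ \big(I^1_{m/N}(I,m\cdot\theta),\ \theta+O(1/N)\big)\,.
\end{equation}
Furthermore, $I\circ h^{-1}=I+G(I,m\cdot\theta)\,m/N$, where $G$ ranges in a bounded subset of $\mathcal W^+$. By Lemma \ref{lem:arith}(1),
\[
L_{\alpha'}\circ h^{-1}\ =\ L_{\alpha'}\,+\,\eps\,G(I,m\cdot\theta)\,.
\]

Let $f=f_{Z,N}$ be given by Lemma \ref{lem:res} for $\Phi'$, $G$ and $l$. By Lemma \ref{lem:arith}(2) and \eqref{eq:coh}, the equation
\[
\partial_{\alpha'}u\ =\ \eps\big(f\circ\Phi'-\av{f\circ\Phi'}_m\big)
\]
has a solution $u\in\cH^-$ with $\|u\|_{c+1}=O(\eps N^C)$. From \eqref{eq:step} we get, in the norm $\|\cdot\|_c$,
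\begin{align*}
(K'+\eps f)\circ\Phi'\circ\phi^1_u\ &=\ L_{\alpha'}+\eps\av{f\circ\Phi'}_m+O(\eps^2N^C)\\
&=\ L_{\alpha'}\circ h^{-1}+O(\eps^2N^C)\,.
\end{align*}
Therefore, the map $\Phi'':=\Phi'\circ\phi_u^1\circ h$ satisfies
\[
(K'+\eps f)\circ\Phi''\ =\ L_{\alpha'}+e\,,\qquad\|e\|_c=O(\eps^2N^C)\,,
\]
as well as $\|\Phi''\|_c=O(N^c)$ and $\|(\Phi'')^{\pm1}\|_1=O(N)$. Put $B:=N^{c+1}$ and $\delta:=B^{-c}$. If $l>C+c(c+1)$, then $\|e\|_c\leq\eps\delta$ for large $N$. By Lemma \ref{lem:arith}(3), Proposition \ref{prp:kam} applies with $\gamma=\eps$. It yields a linearised system
\[
\big(K'+\eps f+f',\ \Phi''\circ\Psi,\ \alpha'\big)\,,\qquad\|f'\|_r+\|\Psi-\id\|_r\ =\ o(1/N)\,.
\]
For $l>n+r$, the function $\eps f+f'$ tends to zero in $C^r$, and its support shrinks to $\{p=0\}$.

It remains to compute the averages. The difference $\Phi''\circ\Psi-\Phi\circ h$ tends to zero uniformly on $S$. In view of \eqref{eq:h},
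\[
\av{\varphi\circ\Phi''\circ\Psi}(I)\ =\ \frac1{(2\pi)^n}\int_{\T^n}\varphi\circ\Phi\big(I^1_v(I,m\cdot\theta),\theta\big)\,d\theta\ +\ o(1)\,.
\]
As $|m|\to\infty$, the pair $(\theta,m\cdot\theta)$ becomes equidistributed in $\T^n\times\T$. Thus, the right-hand side converges to $P_{v,W}\av{\varphi\circ\Phi}(I)$. The convergence is uniform in $I$ by equicontinuity.
\end{proof}

Let $\Delta_\alpha:=\{I\in[0,+\infty)^n\mid\alpha\cdot I=1\}$, with normalised Lebesgue measure. For a linearised system, this is the image under $I\circ\Phi^{-1}$ of the Liouville measure $\mu_K$ of $\{K=1\}$. The time averages of $\varphi$ along $\phi_K^t$ converge to $\av{\varphi\circ\Phi}\circ\Phi^{-1}$.

\begin{prp}\label{prp:erg}
Let $(K,\Phi,\alpha)$ be a linearised system, $\varphi\in C^0(S)$ and $\eta>0$. There exists an approximation $(K_i,\Phi_i,\alpha_i)$ such that the distance in $L^2(\Delta_{\alpha_i})$ of $\av{\varphi\circ\Phi_i}$ from the constants is less than $\eta$.
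\end{prp}
\begin{proof}
Let $\mathcal C$ be the set of uniform limits of $\av{\varphi\circ\Phi_i}$ along approximations of $(K,\Phi,\alpha)$. It contains $\av{\varphi\circ\Phi}$. It is also invariant under $P_{v,W}$ for every $v\perp\alpha$. Indeed, given an approximation, we choose unit vectors $v_i\perp\alpha_i$ converging to $v$, apply Lemma \ref{lem:abc} to each of its terms and take a diagonal sequence.

For $v\perp\alpha$, the flow \eqref{eq:red} preserves $\Delta_\alpha\times\T$ and its measure. Hence, $P_{v,W}$ is a contraction of $L^2(\Delta_\alpha)$. Let $\Pi_v$ be the orthogonal projection given by averaging over the chords of $\Delta_\alpha$ parallel to $v$. We claim that $\Pi_v$ is a strong limit of operators $P_{v,W}$.

On the open unit square consider $W_1(s,t):=\sin\pi s\,\sin\pi t$. Its regular levels are circles, invariant under the quarter turn of the square. On each of them the quarter turn is the Hamiltonian flow of $W_1$ at time $\pm T/4$, where $T$ is the period. Let $W_0:=g\circ W_1$, where $g$ vanishes near $0$, is constant near $1$, and has derivative $T/4$ on a large compact subinterval of $(0,1)$. Then $W_0$ has compact support, and its time-one map is a quarter turn outside a set of arbitrarily small area.

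Write the points of $\Delta_\alpha$ as $I'+Jv$ with $I'\perp v$. Up to a set of small measure, we can fill the interior of $\Delta_\alpha$ with finitely many compact cylinders $O\times[J_-,J_+]$ having disjoint bases $O$. On each of them we put
\[
W\,:=\ \chi(I')\,\pi(J_+-J_-)\,W_0\Big(\frac{J-J_-}{J_+-J_-},\frac\psi\pi\Big)\,,\qquad0\leq\psi\leq\pi\,,
\]
where $\chi$ is supported in the interior of $O$ and equals $1$ on most of it. We extend $W$ by zero to $\Delta_\alpha$, then as an odd function of $\psi$ and a homogeneous function of $I$. Where $\chi=1$ and $0\leq\psi\leq\pi$, the flow \eqref{eq:red} is the flow of $W_0$ in the rescaled variables. So, outside a set of small measure, the final value of $J$ is an affine function of $|\psi|$ which maps $[0,\pi]$ onto $[J_-,J_+]$. For continuous $b$ it follows that $P_{v,W}b$ is as close to $\Pi_vb$ in $L^2$ as we wish. This proves the claim.

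Consequently, the $L^2$-closure of $\mathcal C$ is invariant under all the $\Pi_v$. Let $v_1,\dots,v_{n-1}$ be an orthonormal basis of $\alpha^\perp$. By Halperin's theorem \cite{Hal62}, the powers of a product of finitely many orthogonal projections converge strongly to the projection onto the intersection of their ranges. For $\Pi_{v_1}\cdots\Pi_{v_{n-1}}$ this intersection consists of the functions with vanishing distributional gradient. Hence, the $L^2$-closure of $\mathcal C$ contains a constant.
\end{proof}

For weak mixing we must take the physical time into account. If $f\in\cN$, there is a smooth function $\cD f$, homogeneous of degree zero, with $\partial_pf=(\cD f)\,p$. It satisfies $\|\cD f\|_i\leq C_i\|f\|_{i+2}$. We use the same notation for profiles. Comparing $p$-derivatives, we see that $X_K=(\cD K)\,X_{H_U}$ on $H_U^{-1}(E)$, where $K=K_{U,E}$. We call $\av{\cD K\circ\Phi}$ the \textit{mean time} of a linearised system.

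\begin{prp}\label{prp:wm}
Let $(K,\Phi,\alpha)$ be a linearised system and $\eta>0$. There exists an approximation $(K_i,\Phi_i,\alpha)$ such that the critical set of the mean time of each term has measure less than $\eta$ in $\Delta_\alpha$.
\end{prp}
\begin{proof}
Let $\alpha\in\DC(\gamma,\tau)$, fix $r\geq3$ and take $c$ from Proposition \ref{prp:kam}. As before, $\eps=N^{-l}$ with $l$ large, $N\to\infty$, and the exponents $C$ do not depend on $l$.

Choose a smooth function $\beta(I)$, homogeneous of degree zero and supported in an inner cone, whose critical set in $\Delta_\alpha$ has measure less than $\eta$. On radial functions $z\in C_c^\infty(\R^n)$, the functionals $\int z$ and $\int\cD z$ are non-zero and scale differently. So there is $z$ with $\int z=0$ and $\int\cD z=1$. Put
\[
Z_0(\hat x,p)\,:=\ (2\pi)^n|\det\Omega|\,\beta(I)\,z(p)\,.
\]
By \eqref{eq:coef}, the function $N\av{f_{Z_0,N}\circ\Phi}$ ranges in a bounded subset of $\mathcal W^+$. Applying Lemma \ref{lem:res} to it with $m=(N,0,\dots,0)$, we find a bounded profile $Z_1$ such that $Z:=Z_0-N^{-1}Z_1$ and $f:=f_{Z,N}$ satisfy $\|\av{f\circ\Phi}\|_c=O(\eps N^C)$. Since $\cD f=N^2R^{-2}f_{\cD Z,N}$, the expansion \eqref{eq:zoom} gives
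\begin{equation}\label{eq:Df}
\av{\cD f\circ\Phi}\ =\ N^2\big(\beta+O(1/N)\big)\qquad\text{in }C^1\,.
\end{equation}

Let $u$ solve $\partial_\alpha u=\eps\big(f\circ\Phi-\av{f\circ\Phi}\big)$. By \eqref{eq:step}, we have $(K+\eps f)\circ\Phi\circ\phi^1_u=L_\alpha+e$ with $\|e\|_c=O(\eps^2N^C)$. We apply Proposition \ref{prp:kam} with $B=N$ and $\delta=\eps^{7/4}$. It gives a linearised system $(K+\eps f+f',\Phi\circ\phi_u^1\circ\Psi,\alpha)$ with $\|f'\|_r+\|\Psi-\id\|_r=o(\eps)$. If $\bar\kappa$ and $\bar\kappa_N$ are the old and the new mean time, then
\[
\bar\kappa_N\ =\ \bar\kappa\,+\,\eps\av{\cD f\circ\Phi}\,+\,\av{X_u(\cD K\circ\Phi)}\,+\,o(\eps)\qquad\text{in }C^1\,.
\]
By \eqref{eq:coef}, the $k$-th Fourier coefficient of $u$ is supported in a fixed inner cone and is $O(\eps|k|^\tau)$ in $C^2$, uniformly in $k$ and $N$. The Fourier coefficients of the fixed smooth function $\cD K\circ\Phi$ decay rapidly. So the third term is $O(\eps)$ in $C^1$, and \eqref{eq:Df} yields
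\[
\bar\kappa_N\ =\ \bar\kappa\,+\,\eps N^2\big(\beta+o(1)\big)\qquad\text{in }C^1\,.
\]
At every point where $d\beta\neq0$ we thus have $d\bar\kappa_N\neq0$ for all large $N$, whether or not $d\bar\kappa$ vanishes there. By Fatou's lemma, the critical set of $\bar\kappa_N$ eventually has measure less than $\eta$. A diagonal argument in $r$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $\mathbb B$ be a closed ball containing $\{U_\omega\leq E_1\}$ in its interior. By an arbitrarily $C^\infty$-small compactly supported perturbation of $U_\omega$, we obtain $U_0\in\cP$ which coincides on $\mathbb B$ with a harmonic potential having Diophantine frequencies. Let $\mathcal F$ be the Fr\'echet space of smooth functions supported in $\mathbb B$ and flat at the origin. The set $\mathcal V:=\cP\cap(U_0+\mathcal F)$ is open in $U_0+\mathcal F$. Define
\[
\cU_0\,:=\ \big\{\,U\in\mathcal V\ \big|\ H_U^{-1}(E_k)\text{ is linearisable for every }k\,\big\}
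\]
and let $\cU$ be the closure of $\cU_0$ in $\mathcal V$. This is a Baire space containing $U_0$. It suffices to show that, for each $k$, the conclusions of the theorem hold at the energy $E_k$ for a residual set of $U\in\cU$. We fix $k$ and write $K_U:=K_{U,E_k}$.

We first observe that, if $U\in\cU_0$ and $(K_i,\Phi_i,\alpha_i)$ is an approximation of a linearised system $(K_U,\Phi,\alpha)$, then
\begin{equation}\label{eq:lift}
K_i=K_{U_i}\ \text{ for large }i\,,\quad\text{with }U_i\in\cU_0\ \text{ and }\ U_i\to U\,.
\end{equation}
Indeed, Lemma \ref{lem:pot} realises $K_i$ by changing $U$ near $\{U=E_k\}$. We then restore the linearisability of the levels $E_{k-1},\dots,E_1$, in this order, by Proposition \ref{prp:stab}. Each of these changes takes place near $\{U=E_j\}$ for the level concerned and does not affect the lower levels.

In what follows, $\varphi$ runs through a countable dense subset of $C^0(S)$ and $\eta$ through the numbers $1/j$, $j\geq1$.
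\smallskip

\textit{Periodic orbits.} A linearisable level has exactly $n$ periodic orbits, and all their iterates are non-degenerate. Fix $T\in\mathbb N$. By compactness and the implicit function theorem, on nearby hypersurfaces these $n$ orbits persist, and every orbit of period at most $T$ is an iterate of one of them. So, on an open dense subset of $\cU$, the level has at least $n$ periodic orbits and at most $n$ of minimal period at most $T$. Intersecting over $T$ gives a residual set on which there are exactly $n$.
\smallskip

\textit{Ergodicity.} Consider the set of $U\in\cU$ for which there exists $T>0$ with
\[
\Big\|\frac1T\int_0^T\varphi\circ\phi^t_{K_U}\,dt\,-\,\int\varphi\,d\mu_{K_U}\Big\|_{L^2(\mu_{K_U})}\ <\ \eta\,.
\]
It is open, and it is dense by Proposition \ref{prp:erg} and \eqref{eq:lift}. For such $U$, the orthogonal projection of $\varphi$ onto the invariant functions is within $\eta$ of a constant. On the intersection of these sets, the flow of $K_U$ on $\{K_U=1\}$ is therefore ergodic. The flow of $H_U$ has the same invariant sets and the same null sets, so it is ergodic as well.
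\smallskip

\textit{Weak mixing.} Let $\mathfrak m_U$ be the spectral measure of $\varphi$ for the flow of $H_U$ on the level. Its Fourier transform is the autocorrelation function of $\varphi$, so $\mathfrak m_U$ is weakly continuous in $U$. It follows that
\begin{equation}\label{eq:wmset}
\big\{\,U\in\cU\ \big|\ \mathfrak m_U(\{\sigma\})<\eta\ \text{ whenever }\ \eta\leq|\sigma|\leq1/\eta\,\big\}
\end{equation}
is open. To see that it is dense, consider a linearised system $(K_U,\Phi,\alpha)$. Through $\Phi$, the flow of $H_U$ becomes $\dot I=0$, $\dot\theta=\alpha/\kappa$, where $\kappa:=\cD K_U\circ\Phi$. Since $\alpha$ is Diophantine, $\kappa=\av\kappa+\partial_\alpha g$ for a smooth function $g$. If $\zeta$ is an eigenfunction with frequency $\sigma\neq0$, then
\[
\partial_\alpha\big(e^{-\mathrm i\sigma g}\zeta\big)\ =\ \mathrm i\sigma\av\kappa\,e^{-\mathrm i\sigma g}\zeta\,.
\]
Taking Fourier coefficients, we see that $\zeta$ vanishes almost everywhere outside the set where $\sigma\av\kappa\in\alpha\cdot\Z^n$. This is a countable union of level sets of the mean time. Up to a null set, it is contained in the critical set of the mean time. Hence, $\mathfrak m_U(\{\sigma\})$ is at most $\max|\varphi|^2$ times the Liouville measure of this critical set. The Liouville measure of $H_U$ has a density with respect to $\mu_{K_U}$ which is bounded locally uniformly in $U$. Thus, Proposition \ref{prp:wm} and \eqref{eq:lift} show that the set \eqref{eq:wmset} is dense.

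On the intersection of the sets \eqref{eq:wmset}, every eigenfunction with non-zero frequency is orthogonal to a dense subset of $L^2$, and so it vanishes. This finishes the proof.
\end{proof}

\section*{Appendix}
Here we construct the operator $T_A$ and verify \eqref{eq:abel} and \eqref{eq:abelest}. For $n=1$ and $A=0$ it reduces to Abel's classical inversion formula.

We write $x^2:=(x_1^2,\dots,x_n^2)$. The function $b(x,0)$ is even in each variable. By \cite{Whi43}, $b=\tilde b(I)$ for a smooth function $\tilde b$ on the closed orthant. The operator $\partial_{I_k}$ acts on $b(x,0)$ as $x_k^{-1}\partial_{x_k}$. On even functions it costs two derivatives and gains a factor $(1+|x_k|)^{-1}$. Hence, for every multi-index $\mu$,
\begin{equation}\label{eq:whit}
\big|\partial_I^\mu\tilde b(I)\big|\ \leq\ C_\mu\,\|b\|_{C^{2|\mu|}}\prod_k(1+I_k)^{-\mu_k/2}\,.
\end{equation}
Define
\[
\mathcal J(x)\,:=\ \int_{-x_1}^{x_1}\!\!\cdots\int_{-x_n}^{x_n}e^{-Ay\cdot y/2}\ \tilde b\Big(\frac{x^2-y^2}2\Big)\,dy\,.
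\]
The substitution $y_k=x_kt_k$ shows that $\mathcal J$ is smooth, and it is odd in each variable. For $\Sigma\subseteq\{1,\dots,n\}$, let $A_\Sigma$ be the corresponding principal minor of $A$, with $A_\emptyset=1$. We set
\[
T_Ab\,:=\ 2^{-n}\sum_\Sigma A_\Sigma\,\Big(\prod_{k\in\Sigma}x_k\Big)\Big(\prod_{k\notin\Sigma}\partial_{x_k}\Big)\mathcal J\,.
\]
This function is even in each variable.

To prove \eqref{eq:abelest} we may assume that all $x_k$ are positive. On the domain of integration, $I:=(x^2-y^2)/2$ satisfies $x_k\leq\sqrt{2I_k}+|y_k|$. In view of \eqref{eq:whit}, every derivative of the integrand, of order at most $i$ in $(x,y)$ and of any fixed order in $A$, is
\[
\lesssim\ (1+|y|)^C\,e^{-Ay\cdot y/2}\,\|b\|_{C^{2i}}\,.
\]
The derivative $\partial_x^i\partial_A^j\mathcal J$ is a finite sum of integrals of such terms over the box $\prod_k[-x_k,x_k]$ and its faces. So it is $\lesssim\|b\|_{C^{2i}}$, and \eqref{eq:abelest} follows.

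To prove \eqref{eq:abel} we compare Laplace transforms. For $t\in(0,+\infty)^n$ put
\[
d(t)\,:=\ \det\big(A+\operatorname{diag}(t)\big)\ =\ \sum_\Sigma A_\Sigma\prod_{k\notin\Sigma}t_k\,,
\]
so that $\int_{\R^n}e^{-t\cdot y^2/2-Ay\cdot y/2}\,dy=(2\pi)^{n/2}d(t)^{-1/2}$. We integrate by parts on the positive orthant $\R^n_+$, where the boundary terms vanish since $\mathcal J$ is odd. Then we substitute $I=(x^2-y^2)/2$ and obtain
\begin{align*}
\int_{\R^n}e^{-t\cdot x^2/2}\,T_Ab\,dx\ &=\ d(t)\int_{\R^n_+}e^{-t\cdot x^2/2}\,\mathcal J(x)\,x_1\cdots x_n\,dx\\
&=\ (2\pi)^{n/2}\,d(t)^{1/2}\int_{\R^n_+}e^{-t\cdot I}\,\tilde b(I)\,dI\,.
\end{align*}
Since $dx\,dy=dI\,d\theta$ in action-angle coordinates,
\begin{align*}
\int_{\R^n_+}e^{-t\cdot I}\big\langle e^{-Ay\cdot y/2}\,T_Ab(x)\big\rangle\,dI\ &=\ (2\pi)^{-n/2}\,d(t)^{-1/2}\int_{\R^n}e^{-t\cdot x^2/2}\,T_Ab\,dx\\
&=\ \int_{\R^n_+}e^{-t\cdot I}\,\tilde b(I)\,dI\,.
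\end{align*}
Both sides of \eqref{eq:abel} are continuous and grow at most polynomially. The identity now follows from the injectivity of the Laplace transform.

\end{document}
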